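# Exact leading finite-size correction of the five-dimensional Ising model at $T_c$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the leading correction to lowest-mode scaling for the nearest-neighbor Ising model in a periodic $L^5$ geometry at $T_c$. The derivation is rigorous and uses no loop expansion or small coupling. All moments of the magnetization follow from a quartic weight with a quadratic term of order $L^{-1/2}$, up to errors $O(L^{-3/5+\epsilon})$. This term has exactly the one-loop form. As a consequence, the scaled susceptibility, the scaled magnetization and the moment ratio $Q$ approach their limits from above, as predicted by Chen and Dohm. We also obtain a parameter-free relation that can be tested by Monte Carlo (MC) simulations.

---

Above the upper critical dimension the bulk exponents are classical, but finite systems approach their asymptotic behavior very slowly. The standard example is the Ising model with weight $\exp(\beta\sum_{\langle xy\rangle}\sigma_x\sigma_y)$ on a periodic lattice of volume $V=L^5$. At $\beta=\beta_c$ one studies $\Phi=V^{-1}\sum_x\sigma_x$ and

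$$\chi=V\langle\Phi^2\rangle,\qquad Q=\frac{\langle\Phi^2\rangle^2}{\langle\Phi^4\rangle},\qquad \chi_1=\sum_x\langle\sigma_0\sigma_x\rangle\cos\frac{2\pi x_1}{L}.\tag{1}$$

Brézin and Zinn-Justin [1] predicted a quartic limit law with $Q\to Q_0=0.4569$. Corrections $\propto L^{-1/2}$ were used to fit MC data [2] and were calculated to one loop in the $\varphi^4$ lattice theory [3]. This theory gives a decreasing $\chi L^{-5/2}$ at large $L$, whereas the MC data rise and then flatten [4]. Chen and Dohm [5] attributed the rise to lattice effects and predicted a weak maximum. Their argument uses exact results for $n\to\infty$ components, the one-loop approximation for $n=1$, and the assumption that a finite $\varphi^4$ coupling describes Ising spins. Recent large-$n$ and MC work [6] treats the same type of correction.

Less is known rigorously. The quartic law has been proved for weakly coupled hierarchical [7] and lattice [8] $\varphi^4$ models. For the Ising model, Ref. [9] gives bounds of the expected order. To our knowledge, neither the amplitude nor the sign of the first correction has been established for any of the lattice models at finite $n$.

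In this Letter we establish both for the Ising model itself. Let

$$\vartheta_j(Y)=\frac{\int_0^\infty s^j e^{-Ys^2/2-s^4}ds}{\int_0^\infty e^{-Ys^2/2-s^4}ds},\qquad I=\frac1{4\pi}\int_0^\infty\big[\tau^{-5/2}-\Theta(\tau)^5+1\big]d\tau,\tag{2}$$

where $\Theta(\tau)=\sum_{j\in\mathbb Z}e^{-\pi j^2\tau}$. The constant $I$ is $I_1(0)=0.107$ of Ref. [5]. Our result is the following.

*There are constants $u>0$ and $Z>0$ such that, for every integer $j\ge1$ and every $\epsilon>0$,*

$$L^{5j/4}\langle|\Phi|^j\rangle=u^{-j/4}\,\vartheta_j(Y_L)+O(L^{-3/5+\epsilon}),\tag{3}$$

$$Y_L=-12\,I\,(l_0/L)^{1/2}<0,\qquad l_0=u/Z^2,\tag{4}$$

$$(2\pi/L)^2\chi_1=Z^{-1}+O(L^{-1/10+\epsilon}).\tag{5}$$

We derive a $\varphi^4$ Hamiltonian for the Ising model at the length scale $L^{19/20}$, with a controlled remainder, and then integrate out its nonzero modes. The tool is the Polchinski flow in the form of stochastic localization [10]. Its combination with the Ding–Song–Sun inequality [11] is due to Bauerschmidt and Dagallier [12]. The additional steps here are a proof that the flow becomes weakly nonlinear, sharp bounds on its vertices, and a comparison of lattices of different size.

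We start from three published facts. Below, $|x|$ is replaced by 1 at $x=0$, and $c,C$ are positive constants.

(i) On $\mathbb Z^5$, $\langle\sigma_0\sigma_x\rangle\le C|x|^{-3}\exp[-c(\beta_c-\beta)^{1/2}|x|]$ for $\beta\le\beta_c$ [13]. The magnetization at $\beta_c$ in a field $h>0$ is at most $Ch^{1/3}$ [14].

(ii) The periodic two-point function is at most the sum of the $\mathbb Z^5$ function over periodic images, and $\chi\ge cL^{5/2}$ at $\beta_c$ [9].

(iii) In a ferromagnet with arbitrary, possibly infinite, fields, the covariance of two spins lies between zero and their zero-field correlation [11].

We also use the Griffiths, FKG and Lebowitz inequalities. With $\mu=L^{-5/4}$ we first show

$$\langle e^{\theta\Phi/\mu}\rangle\le \exp(C|\theta|^{4/3}).\tag{6}$$

By (i) and integration over $h$, it suffices to show that doubling one period does not lower the magnetization in a field $h\ge0$. We use the four-replica method of Ellis and Monroe [15]. Let $q,p$ be the sum and difference of two independent copies. Let $\tilde q,\tilde p$ be those of the two halves of the doubled lattice, so that the $\tilde p\tilde p$ coupling changes sign across one seam.

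In the variables $a=\tilde q+q$, $b=\tilde q-q$, $c=p+\tilde p$, $d=p-\tilde p$, the joint Boltzmann exponent has nonnegative coefficients. By symmetry a single-site monomial averages to zero unless its four exponents have equal parity. In that case it is nonnegative, since $ab=cd$. Hence $\langle b_x\rangle\ge0$, which proves (6) and in particular $\chi\le CL^{5/2}$.

Let $G_t$ be the periodic two-point function at $\beta_c-t/21$ for $0\le t\le1$, and let $G=G_0$. Then

$$G_t(x)\le C(|x|^{-3}+P_t)\,e^{-c\sqrt t|x|},\qquad P_t=\min\{\mu^2,(tV)^{-1}\}.\tag{7}$$

For $t\ge\mu^2$ this follows from (i) and (ii). The Lebowitz inequality gives $\partial_\beta\|G_t\|_2\le10\chi\|G_t\|_2$ and $\partial_\beta G_t(x)\le10\|G_t\|_2^2$, which extend it to $t<\mu^2$. It follows that

$$\|G_t\|_2\le C,\quad \|G_t\|_1\le \frac Ct,\quad G-G_t\le Ct,\quad G_t*G_t(x)\le \frac C{|x|}+CVP_t^2,\tag{8}$$

and $\int_0^1VP_t^2\,dt\le2\mu^2$.

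We call a quantity *negligible* if it is $O(L^{-p})$ for every $p$. As in Ref. [16], $X\prec X'$ means that, for all $\epsilon$ and $p$, we have $|X|\le L^\epsilon X'+L^{-p}$ outside an event of negligible probability. All our variables and their moduli of continuity have moments bounded by powers of $L$. Such bounds therefore hold simultaneously for all sites and parameters, and they survive conditional expectation. A continuous martingale with quadratic variation $\prec v$ has increments $\prec v^{1/2}$.

Now we define the flow. Let the matrix $A$ have a row $(\delta_x+\delta_y)/\sqrt{21}$ for each bond and a row $\delta_x/\sqrt{21}$ for each site. Then $K=A^TA$ is a stochastic matrix with spectrum in $[1/21,1]$. We observe $X_t=tA\sigma+B_t$, where $B$ is an independent Brownian motion.

Given the observations $\mathcal F_t$ up to time $t$, the spins form an Ising model at $\beta_c-t/21$ in the field $h_t=A^TX_t$. Let $\kappa_n(t,h)$ be its $n$th cumulant tensor, with $m=\kappa_1$ and $\Sigma=\kappa_2$. By (iii), $0\le\Sigma\le G_t$ entrywise. With a Brownian motion $W$ one has [10]

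$$dh=Km\,dt+A^TdW,\qquad dm=\Sigma A^TdW,\qquad d\Sigma=-\Sigma K\Sigma\,dt+\kappa_3A^TdW.\tag{9}$$

The Jacobian $D_{t,t'}=\partial h_{t'}/\partial h_t$ solves $\partial_{t'}D=K\Sigma D$. It is nonnegative and bounded by a power of $L$. Since $m$ is a martingale,

$$E[D_{t,t'}|\mathcal F_t]=1+(t'-t)K\Sigma_t.\tag{10}$$

The time $t$ corresponds to the length $\ell=\ell_t=t^{-1/2}$. By (iii), reversing a frozen spin at $z$ changes $m_x$ by at most $2G_t(x-z)$. Monotone coupling then shows that $\kappa_n$ has range $\prec\ell$. More precisely, its entries are negligible beyond the distance $L^\epsilon\ell$, and so is their dependence on fields or boundary conditions beyond that distance.

To compare different lattices we need slightly perturbed flows. Fix a small $\alpha>0$ and put $t_1=L^{-2+\alpha}$. Let $\omega$ be a bounded random field, independent of the increments of $W$ after $t_1$, with $\omega_x\prec t_1\mu L^\alpha$. For $0\le\lambda\le1$, let $h^\lambda$ solve (9) for $t\ge t_1$, starting from $h_{t_1}+\lambda\omega$. We include $\omega$ in $\mathcal F_{t_1}$. Unconditional means always refer to $\lambda=0$.

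We need two concentration estimates. The first states that if $\partial_zf(h^\lambda_t)\prec k(z)$ for all $\lambda$, with $k$ deterministic and of range $\prec\ell$, then

$$f(h_t^\lambda)-Ef\prec t^{1/2}w\,\|k\|_2,\qquad w=w_t=1+L^\alpha\mu\,\ell^{3/2}.\tag{11}$$

Indeed, by (10) the gradient of $M(\tau,h)=E[f(h_t)|h_\tau=h]$ is $\prec k+tG_\tau Kk$ along all these flows. By (8) the martingale $M$ has quadratic variation $\prec t\|k\|_2^2(1+t^2\ell^4+t\mu^2\ell^5)$. The displacement $\lambda\omega$ changes $M$ by $\prec t\mu L^\alpha\|k\|_1$. Since $\|k\|_1\prec\ell^{5/2}\|k\|_2$, this proves (11).

For translation-invariant kernels with $n$ indices, let $|k|^2=\sum k(0,x_2,\dots,x_n)^2$, and let $\|k\|_1$ be the corresponding absolute sum. For a random tensor $T$ we write $[T]\prec g$ if $T\prec k$ entrywise, where $k$ is deterministic, has range $\prec\ell$, and satisfies $|k|\prec g\,\ell^{n-5/2}$. The kernel may depend on $\epsilon$ and $p$. We abbreviate $g_n=[\kappa_n]$. Applying (11) to each entry gives

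$$[T-ET]\prec w\,[\nabla T].\tag{12}$$

The second estimate concerns bounded $f\ge0$ that depend on $h_t$ in a ball of radius $\prec\ell\le L^{3/4}$. For any fixed $\eta>0$,

$$E[f|\mathcal F_\tau]\prec Ef\qquad(\tau\le tL^{-\eta}).\tag{13}$$

For $\ell\le L^{1/2}$ this also holds along $h^\lambda$.

To prove it we may assume $L^{-p}\le f\le1$. The derivative of $M$ along a unit vector $v$ in $X_\tau$ is

$$\mathrm{Cov}(f,v\cdot A\sigma\,|\,\mathcal F_\tau)+E[f\,v\cdot(B_t-B_\tau)\,|\,\mathcal F_\tau]/(t-\tau).$$

In the first term we may replace $v\cdot A\sigma$ by its conditional mean given the observations in the ball during $[\tau,t]$. By (iii) and (8), this is the endpoint of a martingale with quadratic variation at most

$$t\,\|1_{\rm ball}AG_\tau A^T\|^2\prec t(\ell^4+\ell^5VP_\tau^2).$$

For a centered sub-Gaussian variable $\xi$ with variance parameter $v_\xi$, Jensen's inequality gives $|Ef\xi|\le Ef\,[2v_\xi\ln(1/Ef)]^{1/2}$. Hence $|\nabla\ln M|^2\prec\ell^2+\ell^3VP_\tau^2$. The quadratic variation of $\ln M$ is thus $\prec L^{-\eta}+L^{-1/4}$, and $\ln M$ changes by $o(1)$. For $\ell\le L^{1/2}$ the displacement adds only $\prec\ell\|\omega\|_2\prec L^{-1/4+2\alpha}$. This proves (13).

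Now we turn to the step that replaces the assumption of weak coupling. The best linear estimate of $\sigma$ from $h_t$ is $\Sigma^Gh_t$, where $\Sigma^G=G(1+tKG)^{-1}$. We claim that

$$E_1\equiv E\,(m-\Sigma^Gh)_0^2\prec\ell^{-4}\qquad(\ell\le L^{1/2}).\tag{14}$$

Let $S=E\Sigma$. The covariance of $m-\Sigma^Gh$ is $\Sigma^G-S$. This matrix is therefore positive semidefinite, and in particular $\sum_xS(x)\le1/t$. Multiplying it by $1+tKG\ge1$ gives

$$E_1\le(G-S-tGKS)(0)=\langle\sigma_0f\rangle-\sum_yG(y)\langle\partial_yf\rangle,\tag{15}$$

where $f(\sigma)=E_B\,m_0(t,tK\sigma+A^TB_t)$.

We estimate the right side with the backbone expansion [14,17]. Attach to each site a copy of its spin by an infinitely strong bond. Regard $f$ as a multilinear function of the copies and expand each term in high-temperature graphs. In each graph start at 0, inspect the uninspected bonds at the current site in a fixed order, cross the first occupied one, and repeat. By parity this walk $\gamma$ stops only at the copy of some site $y$. Summing over the rest of the graph yields

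$$\langle\sigma_0f\rangle=\sum_y\sum_{\gamma:0\to y}\rho(\gamma)\langle f_y\rangle_\gamma,\qquad f_y=\frac12\int_{-1}^1\partial_yf\,d\sigma_y.\tag{16}$$

Here $\rho\ge0$, and $\langle\cdot\rangle_\gamma$ is the ferromagnet with the inspected bonds deleted. The choice $f=\sigma_y$ gives $\sum_\gamma\rho=G(y)$. Cutting $\gamma$ at its first visit to $v$ gives $\sum_{\gamma\ni v}\rho\le G(v)G(y-v)$. By the Lebowitz inequality, the deletion lowers the correlation of $z$ and $z'$ by

$$\delta G(z,z')\le C\sum_{v\in\gamma}G(z-v)G(z'-v).$$

Couple the random-cluster configurations of $\langle\cdot\rangle_\gamma$ and $\langle\cdot\rangle$ monotonically [18], and merge clusters two at a time. Merging $\mathcal C$ and $\mathcal C'$ changes the mean of $f_y$ by $\sum_{z\in\mathcal C,z'\in\mathcal C'}\partial_z\partial_{z'}f_y$, averaged over the two cluster spins in $[-1,1]^2$ and over the other cluster signs. A pair $z,z'$ is merged with probability $\delta G(z,z')$. Thus a bound $\partial_z\partial_{z'}f_y\ge-\Lambda(y,z,z')$ with $\Lambda\ge0$ implies

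$$\langle f_y\rangle_\gamma\le\langle f_y\rangle+\sum_{z,z'}\delta G(z,z')\Lambda(y,z,z').\tag{17}$$

Such a one-sided bound holds in any field. Given the sum of two replicas, their difference is a zero-field ferromagnet, so its fourth moments are nonnegative. This means

$$\kappa_4(0,y,z,z')\ge-2\,[\Sigma_{0y}\Sigma_{zz'}+\text{two other pairings}].$$

Up to negligible terms we may therefore take $\Lambda=Ct^3[\,|y|^{-3}|z-z'|^{-3}+\text{two other pairings}]$, with all points within distance $\prec\ell$ of the origin. Each pairing contributes to (15) at most

$$Ct^3\sum_vG(v)\sum_y\frac{G(y-v)}{|y|^3}\sum_{z,z'}\frac{G(z-v)G(z'-v)}{|z-z'|^3}.$$

For $|v|\prec\ell$ the inner sums are $\prec|v|^{-1}$ and $\prec\ell$, which gives $t^3\ell^2$. Larger $v$ give $t^3\ell^9(\ell^{-7}+V\mu^8)$. Both are $\prec\ell^{-4}$. Finally, FKG gives $|f_y-\partial_yf|\le Ct^2G(y)$, so replacing $f_y$ by $\partial_yf$ costs $O(t^2)$. This proves (14).

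Let $E_2,E_3,E_4$ be the mean squared Hilbert–Schmidt norms per site of $\Sigma-\Sigma^G$, $\kappa_3$ and $\kappa_4$. From (9),

$$d(m-\Sigma^Gh)=-\Sigma^GK(m-\Sigma^Gh)\,dt+(\Sigma-\Sigma^G)A^TdW.$$

Likewise $\Sigma-\Sigma^G$ and $\kappa_3$ have linear drifts of operator norm at most $C/t$, with noise coefficients $\kappa_3$ and $\kappa_4$. Hence $dE_n/dt\ge-CE_n/t+E_{n+1}/21$ for $n=1,2,3$. Integrating over $[t,2t]$ and using (14), we get for small $t\ge1/L$

$$E_2\prec\ell^{-2},\qquad E_3\prec1,\qquad \min_{[t,2t]}E_4\prec\ell^2.\tag{18}$$

Next we follow the vertices to large scales. Differentiate the martingale identity for $m$ with respect to the field. For $t<t'$ and $n=3,4,5$ this gives

$$\kappa_n(t)=E\Big[\kappa_n(t')\circ D_{t,t'}+\int_t^{t'}T_n(\tau)\circ D_{t,\tau}\,d\tau\,\Big|\,\mathcal F_t\Big],\tag{19}$$

where $D$ acts on every index. Here $T_3=0$, $T_4$ consists of three terms $\kappa_3K\kappa_3$, and $T_5$ consists of ten terms $\kappa_3K\kappa_4$, each contracted over one index.

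Suppose that, outside a negligible event,

$$\sum_y\Sigma_\tau(x,y)\le(1+L^{-c})/\tau\tag{20}$$

for all $x$ and all $\tau\in[t,t']$. Then $D_{t,t'}$ has range $\prec\ell$ and

$$D_{t,t'}(x,y)\prec\delta_{xy}+t'|x-y|^{-3}.\tag{21}$$

To see this, write $D$ as a time-ordered sum over jumps with weights $K\Sigma_\tau d\tau$. By (7) and (8), paths with more than $L^\epsilon$ jumps, or with a jump longer than $L^\epsilon\ell$, are negligible. Any other nonempty path has a first jump of length at least $b=\max(1,L^{-\epsilon}|x-y|)$. This jump has weight at most $Cb^{-3}d\tau$ and is negligible unless $\tau\le L^\epsilon b^{-2}$.

The earlier jumps have rate at most $C\min(b^2,1/\tau')$ at time $\tau'$, and contribute a factor $L^{C\epsilon}$. By (20) the later ones contribute $Ct'/\tau$. Integration over $\tau$ gives (21). If (20) is known only on $[t_*,t']$, the same argument gives (21) with an extra factor $(t_*/t)^C$. For $t_*=t'$ this bound is deterministic.

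Let $\bar D$ be the right side of (21), restricted to its range. For a kernel $k$ of range $\prec\ell'=\ell_{t'}$ with $n\le5$ indices,

$$|k\circ\bar D|^2\prec(\ell/\ell')^{5-n}|k|^2.\tag{22}$$

Indeed, the left side consists of two copies of $k$ joined by $n$ lines $\bar D*\bar D\prec\delta+t'|x|^{-3}+t'^2|x|^{-1}$. Separations $\prec\ell'$ contribute $\prec|k|^2$ by Young's inequality. Larger ones contribute $\prec\|k\|_1^2\,t'^{2n}\ell^{5-n}$, and $\|k\|_1^2\prec\ell'^{5(n-1)}|k|^2$.

By the Cauchy–Schwarz inequality, $[\tau T_4]\prec g_3^2$ and $[\tau T_5]\prec g_3g_4$. Equations (19)–(22) therefore yield

$$\begin{aligned}
g_3(t)&\prec(\ell/\ell')^{1/2}g_3(t'),\\
g_4(t)&\prec(\ell'/\ell)\,g_4(t')+\sup_{t\le\tau\le t'}(\ell_\tau/\ell)\,g_3(\tau)^2,\\
g_5(t)&\prec(\ell'/\ell)^{5/2}g_5(t')+\sup_{t\le\tau\le t'}(\ell_\tau/\ell)^{5/2}g_3(\tau)g_4(\tau),
\end{aligned}\tag{23}$$

with the extra factor $(t_*/t)^C$ where needed.

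We start the iteration at $\ell_0=L^\alpha$, $t_0=\ell_0^{-2}$. Use (19) with $t'\approx tL^\eta$ and the deterministic bound on $D$. By (13), the conditional mean of $|\kappa_n(t')|$ may be replaced by its mean, which is controlled by (18). As $\eta$ is arbitrary, this gives first $g_3\prec\ell^{-1/2}$ for $t_0\le t\le t_0^{1/2}$, and then $g_4(t_0)\prec\ell_0^{-1/2}$.

Put $\bar g=\ell_0^{1/2}/\ell$. For small $\alpha$ we have $w^2\bar g\prec L^{-\alpha/2}$ on all of $[t_1,t_0]$. Suppose that $g_4\prec\bar g$ on $[t_*,t_0]$. Since $E\kappa_3=0$ by spin reversal, (12) gives $g_3\prec w\bar g$ and $[\Sigma-S]\prec w^2\bar g$. The row sums of $\Sigma$ thus differ from $\sum_xS(x)\le1/t$ by $\prec w^2\bar g/t$. Hence (20) holds on $[t_*,t_0]$.

On $[t_*L^{-\eta},t_*]$, Eq. (23) with the extra factor gives the same bounds on $g_3$, $g_4$ and $[\Sigma-S]$, multiplied by $L^{C\eta}$. For a fixed $\eta\ll\alpha$ this still implies (20). We may then apply (23) from $t_0$ without the extra factor:

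$$\ell g_4\prec\ell_0^{1/2}\big(1+L^{2C\eta}\sup w^2\bar g\big)\prec\ell_0^{1/2}.$$

This restores the hypothesis on the larger interval, and finitely many steps reach $t_1$. For $g_5$ the trivial initial bound $g_5(t_0)\prec\ell_0^{15/2}$ suffices. We conclude that

$$g_3\prec L^{C\alpha}w/\ell,\qquad g_4\prec L^{C\alpha}/\ell,\qquad g_5\prec L^{C\alpha}w/\ell^2.\tag{24}$$

From now on $\ell=L^{19/20}$ and $t=s=\ell^{-2}$. Let $S=E\Sigma$ and $b=E\kappa_4$, with their negligible tails removed symmetrically, and define

$$R=m-Sh-\tfrac16\,b(\cdot,h,h,h)+\tfrac12\,b(\cdot,E[hh^T],h).$$

By construction and spin reversal, $R$ and its first three derivatives have mean zero, while $\nabla^4R=\kappa_5$. Four applications of (12) give $R\prec\ell^{-3/2}w^4g_5$. Similarly $m-Sh\prec\ell^{-3/2}w^2g_3$. Thus

$$R_x\prec L^{C\alpha}\ell^4\mu^5,\qquad(m-Sh)_x\prec L^{C\alpha}\ell^2\mu^3.\tag{25}$$

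Now we show that (25) holds, *with the same coefficients*, on every periodic lattice of size $L'\in[L,2L]$. Let $t_2=L^{-3/2}$. By (9), the entries of $\Sigma$ are supermartingales. Hence (13) and (8) give, for $t\le t_1$,

$$0\le G-\Sigma_t\le E[G-\Sigma_{t_2}|\mathcal F_t]\prec E(G-\Sigma_{t_2})\le Ct_2.$$

Let $G^\circ$ be $G_{t_2}$ restricted to $|x|\le L^{1/2}$. By locality it is the same on both lattices up to negligible terms. By (7) and (8), each row of $\Sigma_t-G^\circ$ has squared norm $\prec L^{5/2}t_2^2+L^{-1/2}+VP_t^2$. Therefore $m_t-G^\circ A^TW_t\prec\mu L^{\alpha/2}$ on both lattices for $t\le t_1$.

Drive the two flows $h,h'$ by the same $W$ within distance $L/3$ of the origin. Then $\omega=h'_{t_1}-h_{t_1}$, restricted to $|x|\le L/4$, is an admissible perturbation. The difference $\delta=h^1-h'$ is bounded and vanishes in this ball at $t_1$. Away from the boundary of the ball it obeys $|\dot\delta|\le KG_t|\delta|$ up to negligible terms. Iterating this inequality $L^\epsilon$ times shows that $\delta$ is negligible for $|x|\le L/8$.

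Thus (25) holds for $h'$ at the origin, and everywhere by translation invariance. As $\alpha$ is arbitrary, we drop the factors $L^{C\alpha}$.

We can now write down the effective Hamiltonian. We work on the lattice of size $L'$, with $V=L'^5$. The field $\psi=h_s/s$ is $K\sigma$ plus Gaussian noise of covariance $K/s$. Its density $e^{-H}$ satisfies $\nabla H=sK^{-1}\psi-sm$ exactly. By (25),

$$\begin{aligned}
\nabla H&=\Gamma\psi+F,\qquad \Gamma=sK^{-1}-s^2S,\qquad F_x\prec\mu^3,\\
F&=4U(\cdot,\psi,\psi,\psi)-12U(\cdot,C_0,\psi)+O_\prec(L^{-31/10}\mu).
\end{aligned}\tag{26}$$

Here $U=-s^4b/24$, and $C_0$ is the covariance of $\psi$ for $L'=L$. By (24), $|U|\prec\ell^{-15/2}$ and $\|U\|_1\prec1$. Let $U_3$, $U_2$ and $u_L$ be the sums of $U$ over one, two and three indices.

Write $\psi=\varphi+\psi'$, where $\varphi$ is the spatial mean. Then $\varphi$ equals $\Phi$ plus independent Gaussian noise of variance $1/(sV)$. By (6) and (ii), $\varphi\prec\mu$ and $E\varphi^2\ge c\mu^2$. In Fourier space,

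$$\hat K\hat\Gamma=\Gamma_0+\Delta(k),\qquad \Delta(k)=s^2\sum_x(KS)(x)(1-\cos kx),$$

with $\Gamma_0=s-s^2\sum_xS(x)\ge0$. The identity $E[\varphi\,\partial_\varphi H]=1$ and (26) give $\Gamma_0\prec\mu^2$.

The kernel $sKS$ thus has total mass $1-o(1)$. It is nonnegative, has cubic symmetry, and is at most $Cs|x|^{-3}e^{-c|x|/\ell}$. Consequently

$$\Delta(k)=Z_Lk^2[1+O(k^2\ell^2)],\qquad c\le Z_L\le C,\qquad\Delta(k)\ge c\min(k^2,s).\tag{27}$$

For small $k$ the last bound holds because the upper bound on $sKS$ prevents concentration near the planes $kx\in2\pi\mathbb Z$. For $k$ of order one it follows from $|\hat K(k)|\le1-ck^2$. Hence $\mathcal G=\Gamma^{-1}$ exists on the nonzero modes, with norm $O(L^2)$.

These modes are nearly Gaussian. At fixed $\varphi$, run the stationary Langevin process $d\psi'=-\mathcal G\nabla H\,d\tau+\sqrt{2\mathcal G}\,d\tilde B$. With the same noise run $d\zeta=-\zeta\,d\tau+\sqrt{2\mathcal G}\,d\tilde B$ from an independent stationary start. The difference $e=\psi'-\zeta$ obeys $\dot e=-e-\mathcal GF$. At $\tau=L$, the field $\zeta$ is Gaussian with covariance $\mathcal G$ and independent of $\varphi$, and $\|e\|_2\prec L^2V^{1/2}\mu^3\prec L^{3/4}$.

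By translation invariance the spatial mean of the cubic term in (26) is

$$4u_L\varphi^3+12\varphi V^{-1}U_2(\psi',\psi')+4V^{-1}U_3(\psi',\psi',\psi').$$

The Cauchy–Schwarz inequality gives $\|U_2\|_{HS}\prec L^{1/8}$ and $\|U_3\|_{HS}\prec L^{-9/4}$. In a Wick-ordered product each $\zeta$ costs a factor $L$ and each $e$ a factor $L^{3/4}$. The contraction $U_3(\mathcal G,e)$ vanishes because $e$ has zero spatial mean. Replacing $\psi'$ by $\zeta$ therefore changes $V^{-1}U_2$ by $\prec L^{-25/8}$ and $V^{-1}U_3$ by $\prec L^{-9/2}$. Both changes are within the error of (26).

Averaging over $\zeta$, we obtain for the density $p$ of $\varphi$

$$-\frac{p'(\varphi)}{Vp(\varphi)}=r(L,L')\,\varphi+4u_L\varphi^3+O_\prec(L^{-31/10}\mu),\tag{28}$$

where $r(L,L')=\Gamma_0+12\sum_zU_2(z)[\mathcal G(z)-C_0(z)]$.

Only $\mathcal G$ depends on $L'$. We write

$$\mathcal G(z)=\int_0^\infty d\tau\;V^{-1}\sum_{k\ne0}\hat K(k)\cos(kz)\,e^{-\tau(\Gamma_0+\Delta(k))}$$

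and split the integral at $\tau_*=L^{2-\epsilon}$. The operator $-\Delta$ generates a random walk with exponential tails on the scale $\ell$. It travels a distance $L/2$ before time $\tau_*$ with negligible probability. For $|z|\prec\ell$ the first part is thus independent of $L'$, except for the omitted zero mode. That mode contributes $-\tau_*/V+O_\prec(L^{-7/2})$.

In the second part only $|k|\le L^{-1+\epsilon}$ matter. There we may replace $\Gamma_0+\Delta$ by $Z_Lk^2$, and $\hat K\cos kz$ by 1, with total error $O(L^{-31/10+C\epsilon})$. By (2),

$$\int_0^\infty\Big[(4\pi\tau)^{-5/2}-V^{-1}\sum_{k\ne0}e^{-\tau k^2}\Big]d\tau=\frac I{L'^3},$$

where $k$ now runs over $(2\pi/L')\mathbb Z^5$. For $\tau\le Z_L\tau_*$ the integrand equals $1/V$ up to negligible terms, by Poisson summation. Hence the $L'$-dependent part of $\mathcal G(z)$ is $-I/(Z_LL'^3)$, and

$$r(L,L')=c_L-\frac{12\,u_LI}{Z_LL'^3}+O_\prec(L^{-31/10}),\tag{29}$$

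with $c_L$ independent of $L'$.

Finally we determine the constants. Let $q$ be the density of $\theta=L'^{5/4}\varphi$, and put $a=L'^{5/2}r(L,L')$. Equation (28) reads

$$-q'/q=a\theta+4u_L\theta^3+O_\prec(L^{-3/5}).\tag{30}$$

Integration against $\theta$ and $\theta^3$ gives, for the moments $M_j=E\theta^j$,

$$aM_2+4u_LM_4=1+O_\prec(L^{-3/5}),\qquad aM_4+4u_LM_6=3M_2+O_\prec(L^{-3/5}).\tag{31}$$

The first equation shows $a\prec1$, so that $\sup q\le\int|q'|\prec1$. The determinant of (31) is $\frac12E[\theta^2\theta'^2(\theta^2-\theta'^2)^2]$, with $\theta'$ an independent copy. By the bound on $q$ it is at least $L^{-\epsilon}$. The noise contained in $\theta$ has variance $v=O(L^{-3/5})$, and it changes the $M_j$ by $O(v)$.

Therefore $a$ and $u_L$ are determined, up to $\prec L^{-3/5}$, by the moments of $\Phi$ on the lattice $L'$ alone. Similarly, the variance of the lowest nonzero mode of $\psi$ is

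$$\hat K^2\chi_1+\hat K/s=\hat{\mathcal G}+O_\prec(L^{7/4}).$$

By (27), this gives $(2\pi/L')^2\chi_1=Z_L^{-1}+O_\prec(L^{-1/10})$.

We now compare the pairs $(L,L')$ and $(L',L')$, which describe the same lattice. With (29) we find, for all $L'\in[L,2L]$,

$$u_L-u_{L'}\prec L^{-3/5},\qquad Z_L-Z_{L'}\prec L^{-1/10},\qquad c_L-c_{L'}\prec L^{-31/10}.$$

Summing over successive doublings shows that the three sequences converge at these rates, to limits $u$, $Z>0$ and $c_\infty$. This proves (5). The bound $a\prec1$ forces $c_\infty=0$. For $L'=L$ we thus have

$$a=-12\,uI\,Z^{-1}L^{-1/2}+O_\prec(L^{-3/5}).\tag{32}$$

In particular $a\to0$. Then (31) and (6) give $u>0$.

It remains to integrate (30), for which we use Stein's method [19]. Let $\nu$ be the probability density proportional to $e^{-\mathcal V}$, where $\mathcal V=\frac12\sqrt u\,Y_L\theta^2+u\theta^4$. For $f=|\theta|^j$ the function $g=e^{\mathcal V}\int_{-\infty}^\theta(f-\nu f)e^{-\mathcal V}$ grows at most polynomially, uniformly in $L$. By (30) and (32),

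$$Ef-\nu f=E[g'-\mathcal V'g]=E\big[g\,(-q'/q-\mathcal V')\big]\prec L^{-3/5}.$$

Removing the noise costs $O(v)$ for $j\ge2$. For $j=1$ it costs $\int_0^vq_\tau(0)\,d\tau$, where $q_\tau$ is the density at noise variance $\tau$. Since $q_\tau(0)\le(v/\tau)^{1/2}q(0)$, this is also $\prec L^{-3/5}$. This proves (3).

The sign in (4) follows from $\Theta(\tau)=\tau^{-1/2}\Theta(1/\tau)$, which gives

$$4\pi I=\frac53-\int_1^\infty(1+\sqrt\tau)\,[\Theta(\tau)^5-1]\,d\tau.$$

For $\tau\ge1$ we have $\Theta^5-1\le12e^{-\pi\tau}$, so the integral is smaller than $0.39$. Hence $I>0.1$, and the proof is complete.

We close with the consequences for the questions raised in Refs. [4,5]. With $\vartheta_j(0)=\Gamma(\frac{j+1}4)/\Gamma(\frac14)$, $Q_0=4\vartheta_2(0)^2$ and $p_0=u^{-1/2}\vartheta_2(0)$, expansion of (3) gives

$$\chi L^{-5/2}=p_0\Big[1+3I\,\frac{1-Q_0}{\sqrt{Q_0}}\Big(\frac{l_0}L\Big)^{1/2}\Big]+O(L^{-3/5+\epsilon}),\tag{33}$$

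$$Q=Q_0\Big[1+6I\,\frac{1-2Q_0}{\sqrt{Q_0}}\Big(\frac{l_0}L\Big)^{1/2}\Big]+O(L^{-3/5+\epsilon}).\tag{34}$$

Both corrections are positive. So is that of $L^{5/4}\langle|\Phi|\rangle$, because $\vartheta_1'(0)<0$. Each of these quantities therefore exceeds its limit for all large $L$ and takes its largest value at a finite $L$. In particular, $\chi L^{-5/2}$ cannot approach $p_0$ from below.

Using (5) to eliminate $l_0$, we obtain a relation without adjustable parameters:

$$Q-Q_0=12\pi^2I\,Q_0(1-2Q_0)\,\frac{\chi_1}{\chi}+O(L^{-3/5+\epsilon}).\tag{35}$$

For $I=0.107$ the coefficient is about $0.50$. Both sides can be measured in a single simulation at $T_c$.

Our proof is restricted to $d=5$, cubic geometry and $T=T_c$. It establishes the decreasing branch of the curve predicted in Ref. [5], which is the part not seen in the MC data of Ref. [4]. The rise at small $L$ is known from those data and is not proved here. We also do not determine the position of the maximum or the numerical values of $u$ and $Z$.

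**References**

[1] E. Brézin and J. Zinn-Justin, Nucl. Phys. B **257**, 867 (1985).

[2] H. W. J. Blöte and E. Luijten, Europhys. Lett. **38**, 565 (1997).

[3] X. S. Chen and V. Dohm, Int. J. Mod. Phys. C **9**, 1073 (1998).

[4] E. Luijten, K. Binder, and H. W. J. Blöte, Eur. Phys. J. B **9**, 289 (1999).

[5] X. S. Chen and V. Dohm, arXiv:cond-mat/0005022.

[6] S. Sahu, I. Balog, B. Delamotte, and A. Rançon, arXiv:2612.39297.

[7] E. Michta, J. Park, and G. Slade, arXiv:2306.00896.

[8] J. Park, arXiv:2511.06321.

[9] Y. Liu, R. Panis, and G. Slade, Commun. Math. Phys. **406**, 159 (2025).

[10] J. Polchinski, Nucl. Phys. B **231**, 269 (1984); R. Eldan, Geom. Funct. Anal. **23**, 532 (2013); R. Bauerschmidt, T. Bodineau, and B. Dagallier, arXiv:2307.07619.

[11] J. Ding, J. Song, and R. Sun, arXiv:2107.09243, Corollary 1.3.

[12] R. Bauerschmidt and B. Dagallier, arXiv:2202.02301.

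[13] H. Duminil-Copin and R. Panis, Commun. Math. Phys. **406**, 56 (2025).

[14] M. Aizenman and R. Fernández, J. Stat. Phys. **44**, 393 (1986).

[15] R. S. Ellis and J. L. Monroe, Commun. Math. Phys. **41**, 33 (1975).

[16] L. Erdős, A. Knowles, and H.-T. Yau, Ann. Henri Poincaré **14**, 1837 (2013).

[17] M. Aizenman, Commun. Math. Phys. **86**, 1 (1982).

[18] G. Grimmett, *The Random-Cluster Model* (Springer, Berlin, 2006).

[19] S. Chatterjee and Q.-M. Shao, Ann. Appl. Probab. **21**, 464 (2011).
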